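\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}\newcommand{\bH}{\mathbf H}\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\E}{\mathbb E}\newcommand{\p}{\mathbb P}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}\newcommand{\ii}{\mathrm i}
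\newcommand{\ud}{\mathrm d}\newcommand{\bx}{\bar x}\newcommand{\ol}{\overline}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\Wg}{Wg}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[Th]{Remark}
\newtheorem{assum}{Assumption}

\title{Fluctuations for Sobolev test functions in the Single Ring Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bA=\bU\bT\bV$, with $\bU,\bV$ independent Haar unitary matrices and $\bT$ deterministic. Benaych-Georges and Rochet proved a central limit theorem for $\Tr f(\bA)\bM$ when $f$ is analytic. We prove one for $\Tr f(\bA)$ and every $f$ with square integrable gradient. The variance is explicit, and our condition on the singular values is necessary and sufficient. We also show that $\Var\Tr f(\bA)\le\frac14\int|\nabla f|^2$ for every $N$ and $\bT$, and we treat all mesoscopic scales in the bulk. For analytic $f$ and general $\bM$, we remove the regularity assumption on the singular values and relax the norm bounds from $O(1)$ to $o(\sqrt N)$.
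\end{abstract}

\maketitle

\section{Introduction}

Take a deterministic $N\times N$ matrix $\bT$ and two independent Haar unitary matrices $\bU,\bV$, and set $\bA=\bU\bT\bV$. Suppose that the empirical spectral law of $\bT^*\bT$ tends to $\nu$. Under some technical conditions, the Single Ring Theorem of Guionnet, Krishnapur and Zeitouni \cite{GKZ} says that the eigenvalues $\lambda_1,\dots,\lambda_N$ of $\bA$ fill the annulus $S_\nu=\{a_\nu\le|z|\le b_\nu\}$, where
\begin{equation}\label{ab}
a_\nu^{-2}=\int t^{-1}\ud\nu(t),\qquad b_\nu^2=\int t\,\ud\nu(t).
\end{equation}
The next order was studied by Benaych-Georges and Rochet \cite{BR}. Their main theorem gives Gaussian limits for the centered variables $\Tr f(\bA)\bM$, where $f$ is analytic near the annulus and $\bM$ has Hilbert--Schmidt norm $O(\sqrt N)$. We improve it in two directions:
\begin{itemize}
\item[--] for $\bM=\bI$, we allow all test functions of finite Dirichlet energy, and we determine exactly for which $\bT$ the central limit theorem holds;
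\item[--] for general $\bM$, we keep $f$ analytic and weaken the hypotheses on $\bT$.
\end{itemize}

\subsection{Linear spectral statistics of $\bA$}
Non-analytic test functions were first handled by Rider and Vir\'ag \cite{RV}, for Ginibre matrices. Later results cover random normal matrices \cite{AHM}, products of Ginibre or truncated unitary matrices \cite{KOV}, and matrices with i.i.d.\ entries, on the global and mesoscopic scales \cite{CES,CES2}. These works rely on a determinantal or Coulomb gas structure, or on independent entries. For prescribed singular values there are local laws \cite{BG,BES}, but to our knowledge the fluctuations were known only for analytic functions. Such functions see only the two boundary circles, and the general problem is left open in \cite{BR}.

Theorem \ref{main} solves this problem. The non-radial part of the noise depends only on the two radii, and has the same law as for normal matrices. The radial part depends on the whole distribution of the singular values. This also answers a question of \cite{BR} on the characteristic polynomial inside the ring (Corollary \ref{charpol}).

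\subsection{Finite rank projections and matrix entries}
Matrices $\bM$ of bounded rank give access to the entries of $f(\bA)$. The theorem of \cite{BR} requires $\|\bT\|$ to be bounded, as well as $\|\bT^{-1}\|$ when the inner radius is positive. It also requires a bound on the Stieltjes transform of the singular values close to the real axis. Benaych-Georges, C\'ebron and Rochet \cite{BCR} extended its polynomial case to general unitarily invariant matrices with bounded moments, and showed that traces and traceless projections are asymptotically independent. In Theorem \ref{weighted}, the Stieltjes transform condition disappears and the norms need only be $o(\sqrt N)$.

\subsection{Organisation of the paper and proofs}
The results are stated in Section \ref{s:main}. Section \ref{s:proof} proves Theorem \ref{main} and the variance inequality, Section \ref{s:cor} the mesoscopic theorem and the corollaries, and Section \ref{s:w} Theorem \ref{weighted}. The appendix contains the results we quote and two elementary lemmas.

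We do not use Hermitization. Our starting point is the eigenvalue density of Kieburg and K\"osters \cite{KK}, which links the spectrum of $\bA$ to the diagonal of its QR decomposition (see also Dedieu and Shub \cite{DS}). Non-radial statistics then lead to a Toeplitz determinant with a varying symbol, as in \cite{KMS}, except that the symbol is random and rough. Radial statistics are handled by a correlation inequality and a martingale. The QR diagonal was also used by Gorin and Sun \cite{GS}, whose covariance for Lyapunov exponents of long products has the same form as our radial one. In Section \ref{s:w} we use the reversed characteristic polynomial in the manner of Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG}.

\section{Main result}\label{s:main}

Throughout, $N\ge2$ and $\bT\neq0$ is deterministic and depends on $N$. Let $t_1,\dots,t_N$ be the eigenvalues of $\bT^*\bT$ and $\nu_N$ their empirical law. For an $n\times n$ matrix $\bH\ge0$, let $e_j(\bH)$ be the $j$th elementary symmetric function of its eigenvalues, and put
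\[
\hat e_j(\bH)=\tbinom nj^{-1}e_j(\bH),\qquad y_j(\bH)=\hat e_j(\bH)/\hat e_{j-1}(\bH),
\]
with $y_j(\bH)=0$ if $e_j(\bH)=0$. We omit the argument when it is $\bT^*\bT$. By Newton's inequalities,
\[
b_{\nu_N}^2=y_1\ge y_2\ge\dots\ge y_N=a_{\nu_N}^2 .
\]
The numbers $1/y_j$ form the finite $S$-transform of \cite{AFPU}. We shall see that the $y_j$ are the typical squared moduli of the eigenvalues. Our only hypothesis is that they leave no gap.

\begin{assum}\label{gap}
As $N\to\infty$, $\displaystyle\max_{1\le j<N}\Big(\frac1{1+y_{j+1}}-\frac1{1+y_j}\Big)\to0$.
\end{assum}

Let $\dot H^1$ be the space of real $f\in L^2_{\rm loc}(\C)$ with $\nabla f\in L^2(\C)$. We use the representative that agrees with the trace of $f$ on each circle centered at $0$. Writing $f(e^{x/2+\ii\theta})=\sum_nf_n(x)e^{\ii n\theta}$, we have
\[
\cE(f):=\frac1{4\pi}\int_\C|\nabla f|^2=\sum_{n\in\mathbb Z}\int_\R\Big(|f_n'|^2+\frac{n^2}4|f_n|^2\Big).
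\]
Set $X_N(f)=\sum_jf(\lambda_j)-\E\sum_jf(\lambda_j)$. Zero eigenvalues are omitted; their number is almost surely $N-\operatorname{rank}\bT$.

For a probability measure $\nu\ne\delta_0$ on $[0,\infty)$ and $\omega,\omega'>0$, define
\begin{gather*}
F_\nu(\omega)=\int\frac{\omega\,\ud\nu(t)}{\omega+t},\qquad
u_\nu(\omega)=\log\frac{\omega(1-F_\nu(\omega))}{F_\nu(\omega)},\\
J_\nu(\omega,\omega')=\partial_\omega\partial_{\omega'}\log\frac{F_\nu(\omega)-F_\nu(\omega')}{\omega-\omega'} .
\end{gather*}
For $-\infty\le x_-\le x_+\le\infty$, put
\[
\cE_n(f;x_-,x_+)=\int_{x_-}^{x_+}\Big(|f_n'|^2+\frac{n^2}4|f_n|^2\Big)+\frac{|n|}2\big(|f_n(x_-)|^2+|f_n(x_+)|^2\big),
\]
where an infinite endpoint contributes nothing. The limiting variance is
\begin{equation}\label{Sigma}
\Sigma_\nu(f)=\sum_{n\in\mathbb Z}\cE_n(f;\log a_\nu^2,\log b_\nu^2)-\iint f_0'(u_\nu(\omega))f_0'(u_\nu(\omega'))J_\nu(\omega,\omega')\,\ud\omega\,\ud\omega' .
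\end{equation}
The double integral is $0$ when $\nu$ is a Dirac mass. By Lemma \ref{A:Sigma}, $0\le\Sigma_\nu\le2\cE$. Let $W_2$ be the quadratic Wasserstein distance.

\begin{Th}\label{main}
Under Assumption \ref{gap}, for every $f\in\dot H^1$,
\begin{equation}\label{clt}
W_2\big(X_N(f),\,\cN(0,\Sigma_{\nu_N}(f))\big)\longrightarrow0 .
\end{equation}
Conversely, if \eqref{clt} holds for all real $f\in C_c^\infty(\C\setminus\{0\})$, then Assumption \ref{gap} holds.
\end{Th}

\begin{cor}\label{conv}
Suppose that $\nu_N\to\nu\neq\delta_0$ weakly, and that $a_{\nu_N}\to a_\nu$ and $b_{\nu_N}\to b_\nu$ in $[0,\infty]$. Then Assumption \ref{gap} holds, and the finite-dimensional marginals of $(X_N(f))_{f\in\dot H^1}$ converge to those of the centered Gaussian process with variance $\Sigma_\nu$.
\end{cor}

\begin{rmk}
The sum in \eqref{Sigma} is the energy of the bounded harmonic extension of $f$ outside $S_\nu$, as in \cite{RV,AHM}. It is finite only if $\nabla f\in L^2(S_\nu)$, so $H^1$ is the natural regularity. The double integral reflects the fact that the singular values are frozen. For instance, it cancels the variance of $\log|\det\bA|$ when $0<a_\nu\le b_\nu<\infty$.
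\end{rmk}

\begin{rmk}
If $\|\bT\|$ and $\|\bT^{-1}\|$ are bounded, Assumption \ref{gap} holds: apply Corollary \ref{conv} along subsequences. It fails for $\bT=\diag(0,1,\dots,1)$, where $y_{N-1}=1/2$ and $y_N=0$. A random $\bT$ independent of $(\bU,\bV)$ is handled by conditioning, with the conditional mean as centering.
\end{rmk}

The passage to rough test functions rests on an inequality that needs no hypothesis.

\begin{Th}\label{var}
For every $N$, every $\bT$ and every $f\in\dot H^1$,
\[
\Var X_N(f)\le\cE(f-f_0)+\pi\,\cE(f_0)\le\frac14\int_\C|\nabla f|^2,
\]
where $f_0$ stands for the radial part of $f$.
\end{Th}

The constant of the non-radial term is optimal, by Theorem \ref{main}. We do not claim this for the radial term. The next result covers all scales larger than the eigenvalue spacing.

\begin{Th}[Mesoscopic scales]\label{meso}
Suppose only that $\nu_N\to\nu\ne\delta_0$ weakly. Let $a_\nu<|z_0|<b_\nu$, and let $d_N\to\infty$ with $d_N=o(\sqrt N)$. For every $f\in\dot H^1$, the variable $X_N\big(f(d_N(\cdot-z_0))\big)$ converges in $W_2$ to $\cN(0,\cE(f))$.
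\end{Th}

\begin{cor}[Characteristic polynomial inside the ring]\label{charpol}
In the setting of Corollary \ref{conv}, let $\varphi$ be real, smooth, compactly supported in $\{a_\nu<|z|<b_\nu\}$, and of integral $0$. Put $\omega_z=u_\nu^{-1}(\log|z|^2)$. Then $\int\varphi(z)\log|\det(z-\bA)|\,\ud^2z$, once centered, tends to a Gaussian variable with variance
\[
\iint\varphi(z)\varphi(w)\Big(-\frac12\log|z-w|-\frac14\log\frac{F_\nu(\omega_z)-F_\nu(\omega_w)}{\omega_z-\omega_w}\Big)\ud^2z\,\ud^2w .
\]
\end{cor}

This is the covariance of the Gaussian free field, with a smooth radial correction. Finally, we return to analytic functions. The following statement contains the main theorem of \cite{BR}, where random $\bT$ are again obtained by conditioning.

\begin{Th}\label{weighted}
Suppose that $N^{-1}\Tr\bT\bT^*\to b^2\in(0,\infty)$ and $\|\bT\|=o(\sqrt N)$. Either set $a=0$, or suppose also that $N^{-1}\Tr(\bT\bT^*)^{-1}\to a^{-2}<\infty$ and $\|\bT^{-1}\|=o(\sqrt N)$. Let $\bM_1,\dots,\bM_k$ be deterministic, with
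\[
N^{-1}\Tr\bM_i\to\tau_i,\qquad N^{-1}\Tr\bM_i\bM_j^*\to\alpha_{ij},\qquad N^{-1}\Tr\bM_i\bM_j\to\beta_{ij}.
\]
Let $g_i(z)=\sum_ng_{i,n}z^n$ be analytic near $\{a\le|z|\le b\}$. Then the matrices $g_i(\bA)$ are defined with probability tending to one, and $(\Tr g_i(\bA)\bM_i-g_{i,0}\Tr\bM_i)_{i\le k}$ converges in law to a centered complex Gaussian vector $(\cG_i)$ with
\begin{align*}
\E\,\cG_i\cG_j&=\sum_{n\ge1}\big((n-1)\tau_i\tau_j+\beta_{ij}\big)(g_{i,n}g_{j,-n}+g_{i,-n}g_{j,n}),\\
\E\,\cG_i\ol{\cG_j}&=\sum_{n\ge1}\big((n-1)\tau_i\ol{\tau_j}+\alpha_{ij}\big)(g_{i,n}\ol{g_{j,n}}\,b^{2n}+g_{i,-n}\ol{g_{j,-n}}\,a^{-2n}).
\end{align*}
Negative powers are absent when $a=0$. If the $\bM_i$ are traceless, the vector is asymptotically independent of the whole spectrum of $\bA$.
\end{Th}

\begin{rmk}
One cannot replace $o(\sqrt N)$ by $O(\sqrt N)$. For $\bT=\diag(\sqrt N,0,\dots,0)$, the variable $\Tr\bA^2$ tends to the square of a complex Gaussian variable. We make no claim about non-analytic functions with general $\bM$.
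\end{rmk}

\section{Proof of Theorems \ref{main} and \ref{var}}\label{s:proof}

After some reductions and the proof of Theorem \ref{var}, we prove \eqref{clt} in three steps:
\begin{itemize}
\item[{\bf a)}] non-radial statistics are asymptotically Gaussian and independent of the moduli;
\item[{\bf b)}] radial statistics are asymptotically Gaussian;
\item[{\bf c)}] their variance is given by \eqref{Sigma}.
\end{itemize}
The converse comes last. The labels (Q1)--(Q6) refer to Section \ref{A:quoted}.

\subsection{Reductions}\label{s:red}
Let $\cD$ be the set of real $f$ with finitely many nonzero $f_n$, all in $C_c^\infty(\R)$. Any $f\in\dot H^1$ is a limit, for the seminorm $\cE^{1/2}$, of functions of $\cD$. Up to additive constants, the convergence also holds in $L^2$ of each centered circle, locally uniformly in the radius. The law of the spectrum is rotation invariant, so the linear statistics converge in probability, up to constants. Fatou's lemma, applied to the difference of two independent copies, then extends Theorem \ref{var} from $\cD$ to $\dot H^1$.

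Given Theorem \ref{var} and the bound $0\le\Sigma_\nu\le2\cE$, both laws in \eqref{clt} are Lipschitz functions of $f$ for $W_2$, uniformly in $N$. Hence we may always take $f\in\cD$.

For fixed $N$, the spectrum, the $y_j$ and $\Sigma_{\nu_N}(f)$ are continuous in $(t_i)$; for the last one, see Lemma \ref{A:Sigma}. After a perturbation, as small as we wish for each $N$, we may thus assume that \emph{the $t_i$ are positive and distinct}.

\subsection{A triangular model}
Let $\bH_j$ be the upper left $j\times j$ corner of $\bA^*\bA$, and set
\[
L_j=\log\det\bH_j,\qquad x_j=L_j-L_{j-1},\qquad L_0=0 .
\]
The $e^{x_j/2}$ are the diagonal entries of the triangular factor in the QR decomposition of $\bA$. Note that $\sum_jx_j$ is deterministic and that $\E e^{L_j}=\hat e_j$.

\begin{lem}\label{model}
Let $z_j=e^{x_j/2+\ii\theta_j}$, with $\theta_j$ independent uniform angles. For every continuous symmetric function $\Psi$ on $(\C\setminus\{0\})^N$,
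\[
\E\Psi(\lambda)=\E\big[\Psi(z)\det(z_j^{\,j-l})_{j,l=1}^N\big].
\]
\end{lem}

\begin{proof}
First perturb the singular values randomly, so that $\bA$ has a bi-unitarily invariant density. Let $w(z)$ be the integral of this density over the upper triangular matrices with diagonal $z$. It depends only on the $|z_j|$. By (Q1), the eigenvalues in random order have density proportional to $|\Delta(z)|^2w(z)$, where $\Delta(z)=\det(z_j^{N-l})$. In particular $w$ is symmetric. Also by (Q1), the vector $z$ of the lemma has density proportional to $w(z)\prod_j|z_j|^{2(N-j)}$.

Against a symmetric function, we may replace $\ol{\Delta(z)}$ by $N!\prod_j\bar z_j^{N-j}$. This gives the formula up to a constant, and $\Psi=1$ shows that the constant is $1$. Now let the perturbation tend to $0$. All moduli stay in a compact subset of $(0,\infty)$, so both sides converge.
\end{proof}

In particular, the multisets $\{\log|\lambda_j|^2\}$ and $\{x_j\}$ have the same law. Next, let $f\in\cD$ with $f_0=0$, and put
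\[
c_n(x)=f_n(x)e^{-nx/2},\qquad c_n^{(j)}=c_n(x_j),\qquad c^{(j)}(\zeta)=\sum_nc^{(j)}_n\zeta^n ,
\]
so that $f(z_j)=c^{(j)}(z_j)$. Let $\bB(s)$ be the $N\times N$ matrix whose $(j,l)$ entry is the coefficient of $\zeta^{l-j}$ in $\exp(sc^{(j)}(\zeta))$. For a continuous symmetric function $\Phi$ of the log-moduli, integration over the angles gives
\begin{equation}\label{det}
\E\big[\Phi\,e^{sX_N(f)}\big]=\E\big[\Phi(x)\det\bB(s)\big].
\end{equation}
Write $\log\det\bB(s)=\sum_{p\ge1}\cC_ps^p/p!$ as a formal series. Then $\cC_1=0$, and $\cC_2=\Tr\bB''(0)-\Tr\bB'(0)^2=2\sum_{n\ge1}V_n$, where
\begin{equation}\label{Vn}
V_n=\sum_{j\le n\wedge N}|f_n(x_j)|^2+\sum_{j\le N-n}\big(c_n(x_{j+n})-c_n(x_j)\big)c_{-n}(x_{j+n}).
\end{equation}

\subsection{The law of the moduli}
For $\alpha\in\R^N$, let $\p_\alpha$ be the law defined in (Q2). By that statement, $x$ has law $\p_{\alpha^0}$ with $\alpha^0_j=N-j$. Permuting $\alpha$ permutes the coordinates, and adding a constant to $\alpha$ changes nothing. In particular,
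\begin{equation}\label{swap}
e^{nx_{j+n}}\,\p_{\alpha^0}(\ud x)\ \text{ is invariant under the exchange of $x_j$ and $x_{j+n}$.}
\end{equation}
The law $\p_\alpha$ is a linear image of a log-linear density on a Gelfand--Tsetlin polytope, so it is log-concave. The polytope is stable under coordinatewise maximum and minimum. On it, $x_1$ is an increasing function and $x_N$ a decreasing one. By (Q3) and symmetry,
\begin{equation}\label{neg}
\Cov_\alpha(g(x_j),h(x_l))\le0\qquad\text{for $j\ne l$ and $g,h$ nondecreasing.}
\end{equation}
Differentiating in $\alpha$, we obtain the following \emph{monotonicity}: $\p_\alpha(x_j>s)$ is nondecreasing in $\alpha_j$, and it is a symmetric nonincreasing function of the other parameters.

Put $\bx_j=\E x_j$, $\sigma_j^2=\Var x_j$ and $\kappa_j(s)=\Cov(\one_{x_j>s},x_j)\ge0$. Let $y_j=y_1$ for $j<1$ and $y_j=y_N$ for $j>N$.

\begin{lem}\label{moduli}
\begin{itemize}
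\item[(i)] The $x_j$ decrease stochastically with $j$, and $\log y_{j+1}\le\bx_j\le\log y_{j-1}$.
\item[(ii)] $\sum_j\kappa_j(s)\le\pi/2$ for all $s$.
\item[(iii)] There are intervals $I_j\ni\bx_j$, with disjoint interiors, of length at least $2\sigma_j^2/\pi$.
\item[(iv)] $\sigma_j^2\le\pi^2/3$ and $\sigma_j^2\le\pi\log(y_{j-2}/y_{j+2})$.
\end{itemize}
\end{lem}

\begin{proof}
Let $G_j^\theta(s)$ be the probability that $x_j>s$, and $\bx_j^\theta$ the mean of $x_j$, when $\alpha_j^0$ is increased by $\theta$. In $G_{j+1}^{1/2}$ and $G_j^{-1/2}$, the observed coordinate has the same parameter. The other parameters agree, except that one equals $N-j$ in the first case and $N-j-1$ in the second. By monotonicity,
\begin{equation}\label{chain}
G_{j+1}^{-1/2}\le G^0_{j+1}\le G_{j+1}^{1/2}\le G_j^{-1/2}.
\end{equation}

Since $\E e^{L_j}=\hat e_j$, the number $\log y_j$ is the average over $\theta\in[0,1]$ of the mean of $x_j$ when its parameter is $N-j+\theta$ and the others are $\{0,\dots,N\}\setminus\{N-j,N-j+1\}$. Lower the parameter $N$ to $N-j$ and raise $\theta$ to $1$: this gives $\log y_j\le\bx_{j-1}$ for $j>1$. Raise instead the parameter $0$ to $N-j+1$ and lower $\theta$ to $0$: after a global shift by $1$, this gives $\log y_j\ge\bx_{j+1}$ for $j<N$. Finally $\E e^{x_1}=y_1$ and $\E e^{-x_N}=1/y_N$, and Jensen's inequality completes (i).

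Let $\Lambda(\theta)=\log\E e^{\theta(x_j-\bx_j)}$. By (Q2), for $0<|\theta|<1$,
\[
\Lambda''(\theta)=(\varphi'/\varphi)'(\theta)+\sum_{l\ne j}(l-j+\theta)^{-2},
\]
where $\varphi$ is a nonzero real linear combination of the functions $t_i^\theta$ that vanishes at the $N-1$ points $j-l$, $l\ne j$. Any such combination has at most $N-1$ real zeros, counted with multiplicity. For real $\gamma$, the function $\varphi'-\gamma\varphi$ is again such a combination. It has an odd number of zeros in each of the $N-2$ intervals between consecutive zeros of $\varphi$, so it has no multiple zero. Hence $(\varphi'/\varphi)'$ never vanishes. It is negative near the poles, thus everywhere. Therefore $\Lambda''(\theta)\le\sum_{k\ne0}(k+\theta)^{-2}$, and integrating twice gives
\[
e^{\Lambda(\theta)}\le\frac{\pi\theta}{\sin\pi\theta}.
\]
In particular $\sigma_j^2\le\pi^2/3$ and $e^{\Lambda(\pm1/2)}\le\pi/2$.

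The function $2\sinh(v/2)-v$ is increasing, so
\begin{align*}
\kappa_j(s)&\le\Cov\big(\one_{x_j>s},\,2\sinh\tfrac{x_j-\bx_j}2\big)\\
&=e^{\Lambda(1/2)}(G_j^{1/2}-G_j^0)(s)+e^{\Lambda(-1/2)}(G_j^0-G_j^{-1/2})(s)\le\tfrac\pi2(G_j^{1/2}-G_j^{-1/2})(s).
\end{align*}
Summing over $j$ and using \eqref{chain} gives (ii). Integrating over $s$ gives (iii), with $I_j=[\bx_j^{-1/2},\bx_j^{1/2}]$. For $1<j<N$ we have $I_j\subset[\bx_{j+1},\bx_{j-1}]$, and (iv) follows from (i). For $j=1$, convexity of $\Lambda$ gives $\bx_1^{1/2}\le2\log y_1-\bx_1$, so $|I_1|\le2\log(y_1/y_3)$. The case $j=N$ is symmetric.
\end{proof}

We record two consequences. By (iii), for every interval $I$,
\begin{equation}\label{sumvar}
\sum_{j:\,\bx_j\in I}\sigma_j^2\le\frac\pi2|I|+2\max_{j:\,\bx_j\in I}\sigma_j^2 .
\end{equation}
By (i) and (iv), under Assumption \ref{gap} and for fixed $r$ and $k$,
\begin{equation}\label{small}
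\max_{j:\,|\bx_j|\le r}\big(\sigma_j+\log(y_{j-k}/y_{j+k})\big)\longrightarrow0 .
\end{equation}

\subsection{Proof of Theorem \ref{var}}
By rotation invariance, $X_N(f_0)$ and $X_N(f-f_0)$ are uncorrelated. We bound them separately.

\emph{The radial part.} Let $h_1,\dots,h_N$ be Lipschitz functions, and let $k_{jl}(s,s')=\Cov(\one_{x_j>s},\one_{x_l>s'})$. Then
\[
\Var\sum_jh_j(x_j)=\sum_{j,l}\iint h_j'(s)h_l'(s')k_{jl}(s,s')\,\ud s\,\ud s' .
\]
We have $k_{jj}\ge0$, and $k_{jl}\le0$ for $l\ne j$ by \eqref{neg}. Since $\sum_lx_l$ is constant, $\sum_l\int k_{jl}(s,s')\,\ud s'=0$. Hence $\sum_l\int|k_{jl}(s,s')|\,\ud s'=2\kappa_j(s)$, and the inequality $2|vv'|\le v^2+v'^2$ gives
\begin{equation}\label{schur}
\Var\sum_jh_j(x_j)\le2\sum_j\int h_j'(s)^2\kappa_j(s)\,\ud s .
\end{equation}
With Lemma \ref{moduli}(ii), this yields $\Var X_N(f_0)\le\pi\int f_0'^2=\pi\cE(f_0)$.

\emph{The non-radial part.} Suppose that $f_0=0$. By \eqref{det}, $\Var X_N(f)=2\sum_{n\ge1}\E V_n$. Fix $n\ge1$ and write $c=c_n$, $x=x_j$, $x'=x_{j+n}$. As $c_{-n}(v)=e^{nv}\ol{c(v)}$, the symmetry \eqref{swap} shows that the $j$th term of the second sum in \eqref{Vn} has mean
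\[
\E\big[e^{nx'}|c(x)-c(x')|^2\one_{x>x'}\big].
\]
By the Cauchy--Schwarz inequality, this is at most
\[
\frac1n\int|c'(v)|^2e^{nv}\,\E\big[(1-e^{-n(x-x')})\one_{x'\le v<x}\big]\ud v .
\]
By \eqref{swap} again, the last expectation equals $\p(x_j>v)-\p(x_{j+n}>v)$, which telescopes in $j$. Moreover $|c'|^2e^{nv}=|f_n'-\frac n2f_n|^2$. Therefore
\[
\E V_n\le\frac1n\sum_{j\le n\wedge N}\E\Big[n|f_n(x_j)|^2+\int_{-\infty}^{x_j}\big|f_n'-\tfrac n2f_n\big|^2\Big]
=\frac1n\sum_{j\le n\wedge N}\E\,\cE_n(f;-\infty,x_j).
\]
Finally, $\frac n2|f_n(v)|^2\le\int_v^\infty(|f_n'|^2+\frac{n^2}4|f_n|^2)$ for all $v$. So $\E V_n\le\cE_n(f;-\infty,\infty)$, and we sum over $n$. \qed

\subsection{Proof of a): non-radial statistics}
We treat the global and mesoscopic scales together. Fix $K\ge1$ and let $d=d_N\ge1$. Consider real functions $f$, possibly depending on $N$, such that $f_n=0$ unless $d/K\le|n|\le Kd$, and
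\begin{equation}\label{class}
f_n(x)=d^{-1}\psi_n(dx),\qquad\operatorname{supp}\psi_n\subset[-K,K],\qquad\sup_{n,N}\|\psi_n\|_{C^2}<\infty .
\end{equation}
The functions $c_n$ then have the same form. We work in one of two regimes:
\begin{itemize}
\item[(G)] $d=1$ and Assumption \ref{gap} holds;
\item[(M)] $d\to\infty$, $d=o(\sqrt N)$, and $\nu_N\to\nu$ weakly with $a_\nu<1<b_\nu$.
\end{itemize}

\begin{propo}\label{angular}
Let $v_N=\sum_n\cE_n(f;\bx_N,\bx_1)$, and let $\cG$ be a standard real Gaussian variable. For each $p\ge1$, uniformly over continuous symmetric functions $\Phi$ of the moduli with $|\Phi|\le1$,
\[
\E[\Phi X_N(f)^p]-v_N^{p/2}\,\E\cG^p\;\E\Phi\longrightarrow0 .
\]
\end{propo}

The sequence $v_N$ is bounded. By \eqref{det}, it suffices to prove that $\cC_2-v_N\to0$, and that $\cC_p\to0$ for $p\ge3$, in every $L^q$. In this subsection, $o(\cdot)$ and $O(\cdot)$ are understood in every $L^q$, $q<\infty$, uniformly in the indices.

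\subsubsection{Increments of the symbol}
Let $\chi$ be the nearest point projection of $\R$ onto $[-K-1,K+1]$, and let $\rho(x,x')=|\chi(dx)-\chi(dx')|$. Then
\[
|c_n|\le C/d,\qquad|c_n(x)-c_n(x')|\le C\rho(x,x')/d .
\]
We claim that, for each $q$ and uniformly in $|n|=O(d)$,
\begin{equation}\label{incr}
\max_j\|\rho(x_{j+n},\bx_j)\|_q\to0,\qquad\sum_j\|\rho(x_{j+n},\bx_j)\|_q^2=O(d).
\end{equation}
Since $\bx_j$ is monotone, $\sum_j\rho(\bx_{j+n},\bx_j)=O(d)$. It is therefore enough to prove \eqref{incr} for $n=0$, together with $\max_j\rho(\bx_{j+1},\bx_j)=o(1/d)$. Now $\rho(x_j,\bx_j)\le d|x_j-\bx_j|$, and the left side vanishes unless the right side exceeds $d|\bx_j|-K-1$. By the tail bound in (Q4),
\begin{equation}\label{tail}
\|\rho(x_j,\bx_j)\|_q\le C\,d\sigma_j\,e^{-cd|\bx_j|}\qquad\text{whenever }d\sigma_j\le2,
\end{equation}
with $C,c>0$ depending on $q$ and $K$. In regime (G), the claim follows from \eqref{tail}, \eqref{sumvar} and \eqref{small}.

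In regime (M), Lemmas \ref{A:sym} and \ref{moduli} provide $\eps>0$ and indices $j_+<j_-$ with the following properties: $\bx_{j_+}\ge\eps$, $\bx_{j_-}\le-\eps$, and both $\sigma_j^2$ and $\bx_j-\bx_{j+1}$ are $O(1/N)$ for $j_+\le j\le j_-$. For these $j$ we use \eqref{tail} and \eqref{sumvar}, and note that $d/N=o(1/d)$. For the other $j$, stochastic monotonicity gives $\p(\rho(x_j,\bx_j)\ne0)\le Ce^{-c\sqrt N}$. This proves \eqref{incr}.

Call an \emph{increment at $j$} any $\rho(x_{j+n},\bx_j)$ or $\rho(x_{j+n},x_{j+n'})$ with $n,n'=O(d)$. By \eqref{incr} and H\"older's inequality, a product of two increments at $j$, with fixed shifts, sums over $j$ to $O(d)$. A product of three or more sums to $o(d)$.

\subsubsection{The coefficients $\cC_p$ for $p\ge3$}
We have $\cC_p=(p-1)!\sum_j\Gamma_j$, where $\Gamma_j$ is the coefficient of $s^{p-1}$ in $(\bB'\bB^{-1})_{jj}$. Put $D=\lceil pKd\rceil$. Expanding $\bB^{-1}$ around $\bI$ shows that $\Gamma_j$ is a sum of $O(d^{p-1})$ monomials
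\[
c_{n_1}^{(l_1)}\cdots c_{n_p}^{(l_p)},\qquad n_1+\dots+n_p=0,\quad|l_i-j|\le D,
\]
with bounded coefficients.

\emph{Corners.} In $\sum_{j\le D}\Gamma_j$, replace every $x_l$ by $\bx_1$. By \eqref{incr}, this costs $o(1)$. We may then compute with the half-infinite Toeplitz matrix of a fixed symbol $e^{sc}$, for which we use a classical commutator argument \cite{Wid}. This matrix equals $e^{s\bP}e^{s\bQ}$, where $\bP$ and $\bQ$ are the upper and lower triangular parts of the Toeplitz matrix of $c$. So $\bB'\bB^{-1}=\bP+e^{s\bP}\bQ e^{-s\bP}$. The coefficient of $s^{p-1}$ is a multiple of $[\bP,[\bP,\dots[\bP,\bQ]]]$, and is supported in the corner of size $D$. Since $[\bP,\bQ]$ has finitely many nonzero entries and $p\ge3$, its trace is $0$. Thus $\sum_{j\le D}\Gamma_j=o(1)$. The opposite corner is handled by reversing the indices.

\emph{Bulk.} For $D<j\le N-D$, we may compute with matrices indexed by $\mathbb Z$, extending $(x_j)$ arbitrarily. For a sequence of symbols $g=(g^{(j)})$, put $\Op(g)_{jl}=g^{(j)}_{l-j}$ and
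\[
(\cL g)^{(j)}=\sum_ng_n^{(j)}\zeta^n\big(1-e^{s(c^{(j+n)}-c^{(j)})}\big).
\]
Row $j$ of $\Op(g)\bB$ has symbol $\sum_ng_n^{(j)}\zeta^ne^{sc^{(j+n)}}$. Hence
\[
\Op(ge^{sc})=\Op(g)\bB+\Op\big((\cL g)e^{sc}\big).
\]
Since $\bB'=\Op(ce^{sc})$ and $\cL$ raises the order in $s$, iteration gives $\bB'\bB^{-1}=\sum_{k\ge0}\Op(\cL^kc)$. Each power of $s$ comes with one difference. So $\Gamma_j$ is a sum of $O(d^{p-1})$ terms, each bounded by $Cd^{-p}$ times a product of $p-1$ increments at $j$. For $p\ge4$, the bulk sum is therefore $o(1)$.

For $p=3$, the terms in $s^2$ of $\cL c+\cL^2c$ give
\[
\Gamma_j=\sum_{n+k+k'=0}c_n^{(j)}\,(u_{j+n}-u_j)\Big(v_{j-k'}-v_j-\frac{v_{j+n}-v_j}2\Big),
\]
where $u_j=c_k^{(j)}$ and $v_j=c_{k'}^{(j)}$. Replacing $c_n^{(j)}$ by $c_n(\bx_j)$ creates a third increment, so it costs $o(1)$ in total. After symmetrization in $(k,k')$, the factor that multiplies $c_n(\bx_j)$ becomes $R_j/2$, with
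\begin{align*}
R_j={}&(u_jv_j-u_{j-k-k'}v_{j-k-k'})-(u_{j-k}v_j-u_{j-k-k'}v_{j-k'})\\
&-(u_jv_{j-k'}-u_{j-k}v_{j-k-k'}).
\end{align*}
Sum $R_j$ over any interval of bulk indices. The three brackets telescope, with steps $k+k'$, $k'$ and $k$. Near each endpoint $e$ they leave $O(d)$ products, each equal to $c_k(\bx_e)c_{k'}(\bx_e)+o(d^{-2})$. The signs of these products add up to $\pm((k+k')-k'-k)=0$. So every partial sum of the $R_j$ is $o(1/d)$.

The sequence $c_n(\bx_j)$ has supremum and total variation $O(1/d)$. By Abel summation, each of the $O(d^2)$ pairs $(k,k')$ contributes $o(d^{-2})$. Hence $\cC_3=o(1)$.

\subsubsection{The coefficient $\cC_2$}
Fix $n\in[d/K,Kd]$. Let $g$ and $h$ be the primitives of $c_n'c_{-n}$ and $c_n'c_{-n}'/n$ that vanish at $-\infty$. For all $x,x'$,
\begin{align*}
\big(c_n(x')-c_n(x)\big)c_{-n}(x')={}&g(x')-g(x)+\big(h(x)-h(x')\big)\tanh\frac{n(x-x')}2\\
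&+O\big(d^{-2}\rho(x,x')^3\big),
\end{align*}
and the term with $\tanh$ is $O(d^{-2}\rho(x,x')^2)$. Indeed, all terms vanish unless the segment between $dx$ and $dx'$ meets $[-K,K]$. If it does, then $\rho(x,x')\ge\min(1,d|x-x'|)$, and Taylor's formula applies. Inserting this in \eqref{Vn}, we get
\begin{equation}\label{Vn2}
V_n=\sum_{j\le n}|f_n(x_j)|^2+\sum_{j\le N-n}\big((h-g)(x_j)-(h-g)(x_{j+n})\big)-W+o(1/d),
\end{equation}
where $W=\sum_{j\le N-n}W_j$ and
\[
W_j=\big(h(x_j)-h(x_{j+n})\big)\Big(1-\tanh\frac{n(x_j-x_{j+n})}2\Big).
\]

We show that $W=o(1/d)$. Let $\tau_j$ exchange $x_j$ and $x_{j+n}$. By \eqref{swap}, the measure $(1-\tanh\frac n2(x_j-x_{j+n}))\p_{\alpha^0}$ is invariant under $\tau_j$. Thus $W_j$ is orthogonal to $W+W\circ\tau_j$, and
\[
2\E|W|^2=\sum_j\E\big[W_j\,\ol{(W-W\circ\tau_j)}\big].
\]
Write $W=W'-W''$, where $W''$ collects the terms with $\tanh$. The sum $W'$ telescopes. It is changed by $\tau_j$ for only $O(d)$ values of $j$, and then by $O(d^{-2})$ times an increment. In $W''$, the map $\tau_j$ changes at most three terms. Before and after the exchange, each of them is $O(d^{-2})$ times a squared increment at $j$. Finally, $W_j$ is $O(d^{-2})$ times an increment. Hence $\E|W|^2=o(d^{-3})$. As $W'$ and $W''$ are $O(1/d)$ in every $L^q$, interpolation gives $W=o(1/d)$.

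The second sum in \eqref{Vn2} telescopes too, and $n(h-g)'=|f_n'-\frac n2f_n|^2$. By \eqref{incr},
\[
V_n=n|f_n(\bx_1)|^2+\int_{\bx_N}^{\bx_1}\big|f_n'-\tfrac n2f_n\big|^2+o(1/d)=\cE_n(f;\bx_N,\bx_1)+o(1/d).
\]
Summing over $n$ gives $\cC_2=v_N+o(1)$ and proves Proposition \ref{angular}. \qed

\subsection{Proof of b): radial statistics}

\subsubsection{A martingale}
Let $\cF_n$ be generated by the spectra of $\bH_n,\dots,\bH_N$. Given $\cF_n$, the matrix $\bH_n$ is unitarily invariant. If its eigenvalues are $\mu_i$, it follows that
\[
\det(z+\bH_{n-1})=\sum_iw_i\prod_{k\ne i}(z+\mu_k),
\]
with $w$ conditionally uniform on the simplex. Let $p_i^j$ be the numbers attached to $\bH_n$ in Lemma \ref{A:sym}. For $0\le j<n$ and $m=n-j$,
\[
Z_{n,j}:=\frac{\hat e_j(\bH_{n-1})}{\hat e_j(\bH_n)}=n\sum_iw_i\frac{p_i^j}m,\qquad\E[Z_{n,j}\,|\,\cF_n]=1 .
\]
So $\hat e_j(\bH_n)$ is a martingale as $n$ decreases from $N$ to $j$, and it ends at $e^{L_j}$.

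Linear forms in $w$ are log-concave, and $\Cov(w_i,w_k)=(n\delta_{ik}-1)/(n^2(n+1))$. Hence $\|n\sum_i\beta_iw_i-\sum_i\beta_i\|_q\le C_q|\beta|_2$ for every $\beta\in\R^n$. By Lemma \ref{A:sym}, $|p^j/m|_2^2\le1/m$ and $|p^j/m-p^{j-1}/(m+1)|_1\le2/(m+1)$. Therefore
\begin{equation}\label{Zq}
\|Z_{n,j}-1\|_q\le C_qm^{-1/2},\qquad\|Z_{n,j}-Z_{n,j-1}\|_q\le C_qm^{-1}.
\end{equation}
By convexity, $\E Z_{n,j}^{-1/2}\le\E(nw_1)^{-1/2}\le\sqrt\pi$, so $\log Z_{n,j}$ is bounded in every $L^q$. The event $\{Z_{n,j}<1/2\}$ has probability $O(m^{-6})$. Treating it separately, we get
\begin{equation}\label{logZ}
\big\|\log Z_{n,j}-(Z_{n,j}-1)+\tfrac12(Z_{n,j}-1)^2\big\|_2\le Cm^{-3/2}.
\end{equation}

By \eqref{Zq} and \eqref{logZ}, $\log(Z_{n,j}/Z_{n,j-1})$ is a martingale increment of $L^2$ norm $O(1/m)$, plus a term of norm $O(m^{-3/2})$. Summing these increments gives, for $1\le j\le n$,
\begin{equation}\label{local}
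\|\log y_j(\bH_n)-\log y_j\|_2\le C(n-j+1)^{-1/2},\qquad\|x_j-\log y_j\|_2\le C .
\end{equation}
For the second bound we used $x_j=\log y_j(\bH_j)-\log Z_{j,j-1}$. All these constants are absolute.

\subsubsection{Its bracket}
Let $j\le l<n$, $m=n-l$ and $m'=n-j$. With $S_{j,l}=\sum_ip_i^jp_i^l$,
\[
v_n(j,l):=\E\big[(Z_{n,j}-1)(Z_{n,l}-1)\,\big|\,\cF_n\big]=\frac n{n+1}\,\frac{S_{j,l}}{mm'}-\frac1{n+1}.
\]

\begin{lem}\label{bracket}
We have $\|v_n(j,l)-\E v_n(j,l)\|_2\le Cm^{-5/4}$. If $j<l$ and $\vartheta=\frac{(j+1)y_{l+1}}{(l+1)y_{j+1}}$, then
\begin{equation}\label{Sjl}
\Big\|\frac{S_{j,l}}{mm'}-\frac{1-\vartheta}{l-j+(1-\vartheta)m}\Big\|_2\le\frac{Cm^{-1/2}}{l-j+(1-\vartheta)m}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{A:sym}, $S_{j,l}$ decreases by an amount in $[0,1]$ when either index increases by one. Let $j<l$, and define $\vartheta_n\in(0,1]$ like $\vartheta$, with $\bH_n$ in place of $\bT^*\bT$. Eliminating $\mu_i$ in \eqref{rec} gives
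\[
(1-p_i^{j+1})p_i^l=\frac{m\vartheta_n}{m'}\,(1-p_i^{l+1})p_i^j .
\]
Summing over $i$, we get $|m'(m-S_{j,l})-m\vartheta_n(m'-S_{j,l})|\le m'$. Since $0\le S_{j,l}\le m'$, this implies
\[
\big|mm'(1-\vartheta)-(m'-\vartheta m)S_{j,l}\big|\le m'+mm'|\vartheta_n-\vartheta| .
\]
By \eqref{local}, $\|\vartheta_n-\vartheta\|_2\le Cm^{-1/2}$, and \eqref{Sjl} follows.

The first assertion is trivial for $m<32$. Otherwise, let $h=\lceil m^{3/4}\rceil\le m/2$. We have $|S_{j,l}-S_{j,l+h}|\le h$. By \eqref{Sjl}, $S_{j,l+h}$ is within $Cm'\sqrt m/h$ of a constant in $L^2$. Divide by $mm'$.
\end{proof}

\subsubsection{Linearization}
From now on Assumption \ref{gap} is in force. Passing to a subsequence, we suppose that $\log y_N$ and $\log y_1$ converge in $[-\infty,\infty]$, and we call $I$ the open interval between their limits. For real $\phi\in L^2(\R)$, let $Y(\phi)$ be the centered sum $\sum_jg(x_j)$, where $g'=\phi$. Then $\|Y(\phi)\|_2^2\le\pi\|\phi\|_2^2$, and $X_N(f_0)$ has the law of $Y(f_0')$.

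Let $\phi$ be a step function supported in $[-r,r]$. We claim that
\begin{equation}\label{lin}
Y(\phi)-\sum_j\phi(\bx_j)(x_j-\bx_j)\longrightarrow0\quad\text{in }L^2 .
\end{equation}
By \eqref{schur}, the variance of this difference is at most $2\sum_j\int(\phi(s)-\phi(\bx_j))^2\kappa_j(s)\,\ud s$. In the region $|s-\bx_j|\le\eps$, only points $s$ within $\eps$ of a jump count. They contribute $O(\eps)$, by Lemma \ref{moduli}(ii). Elsewhere, the integrand vanishes unless $|s-\bx_j|\ge r_j:=\max(\eps,|\bx_j|-r)$, and
\[
\int_{|s-\bx_j|\ge r_j}\kappa_j(s)\,\ud s=\E\big[|x_j-\bx_j|(|x_j-\bx_j|-r_j)_+\big]\le C\sigma_j^2e^{-r_j/(2\sigma_j)} .
\]
The sum of these bounds tends to $0$, by \eqref{sumvar}, \eqref{small} and $\sigma_j^2\le\pi^2/3$. This proves \eqref{lin}.

Step functions that vanish near the endpoints of $I$ are dense in $L^2(\R)$. By \eqref{lin}, their part outside $I$ does not contribute. So it is enough to consider
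\begin{equation}\label{step}
\phi=\sum_i\beta_i\one_{(s_i,\infty)},\qquad\sum_i\beta_i=0,\qquad s_i\in I .
\end{equation}
Then \eqref{lin} says that $Y(\phi)-\sum_i\beta_i(L_{j_i}-\E L_{j_i})\to0$, where $j_i=\#\{j:\bx_j>s_i\}$. By Assumption \ref{gap}, $\log y_{j_i+1}\to s_i$. Moreover $j_i$, $N-j_i$ and the gaps between distinct $j_i$ all tend to infinity.

\subsubsection{Gaussian limit}
Let $j$ be one of the $j_i$, and let $k=k_N\to\infty$ slowly. By \eqref{small}, we may assume that $\sigma_{j+1}+\dots+\sigma_{j+k}\to0$. The centered version $\Xi$ of $L_j-L_{j+k}$ is then log-concave with vanishing variance. We have
\begin{gather*}
L_j-\log\hat e_j(\bH_{j+k})=\Xi-\log\E[e^\Xi\,|\,\cF_{j+k}],\\
\E[\Xi\,|\,\cF_{j+k}]\le\log\E[e^\Xi\,|\,\cF_{j+k}]\le\E[e^\Xi-1\,|\,\cF_{j+k}].
\end{gather*}
By (Q4), $L_j-\log\hat e_j(\bH_{j+k})\to0$ in $L^2$.

Next, expand $\log\hat e_j(\bH_{j+k})-\log\hat e_j=\sum_{n>j+k}\log Z_{n,j}$ with \eqref{logZ}. The remainders sum to $O(k^{-1/2})$ in $L^2$. So do the martingale increments $(Z_{n,j}-1)^2-v_n(j,j)$. By Lemma \ref{bracket}, $\sum_{n>j+k}v_n(j,j)$ is within $O(k^{-1/4})$ of its mean. Therefore
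\begin{equation}\label{LM}
L_j-\E L_j-\cM_j\longrightarrow0\ \text{ in }L^2,\qquad\text{where }\cM_j=\sum_{n>j+k}(Z_{n,j}-1).
\end{equation}

The martingale $\sum_i\beta_i\cM_{j_i}$ has bounded variance, being close to $Y(\phi)$. By \eqref{Zq}, the third absolute moments of its increments sum to $O(k^{-1/2})$. By Lemma \ref{bracket}, its bracket is within $O(k^{-1/4})$ of its mean. By (Q5),
\begin{equation}\label{radclt}
W_2\big(Y(\phi),\,\cN(0,\Var Y(\phi))\big)\longrightarrow0 .
\end{equation}
By density, this holds for all $\phi\in L^2(\R)$.

\subsection{Proof of c): the limit variance}
Write $F,u,J$ for the functions attached to $\nu_N$, and put
\[
\cQ_N(\phi,\psi)=\int_{\log y_N}^{\log y_1}\phi\psi-\iint\phi(u(\omega))\psi(u(\omega'))J(\omega,\omega')\,\ud\omega\,\ud\omega' .
\]
We show that $\E Y(\phi)Y(\psi)-\cQ_N(\phi,\psi)\to0$. Both forms are bounded on $L^2(\R)$ uniformly in $N$, and both vanish asymptotically on functions supported away from the closure of $I$. By density, we may take $\phi,\psi$ as in \eqref{step}, \emph{with no common jump}.

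Let $j<l$ be indices attached to two distinct jumps. Then $\vartheta$ stays bounded away from $1$, so the right side of \eqref{Sjl} is $O(m^{-3/2})$. Choose $k$ so that also $k=o(l-j)$. Comparing sums with integrals,
\begin{align*}
\E\cM_j\cM_l&=\sum_{n=l+k+1}^N\Big(\frac n{n+1}\,\frac{1-\vartheta}{l-j+(1-\vartheta)(n-l)}-\frac1{n+1}\Big)+o(1)\\
&=\log\frac{(N-j)-\vartheta(N-l)}{l-j}-\log\frac Nl+o(1).
\end{align*}
Let $\omega=e_{j+1}/e_j$ and $\omega'=e_{l+1}/e_l$, so that $\omega'/\omega=\vartheta(N-l)/(N-j)$. By \eqref{darroch}, $NF(\omega)=N-j+O(1)$ and $NF(\omega')=N-l+O(1)$. Hence $u(\omega)=\log y_{j+1}+o(1)$, and similarly for $\omega'$. Moreover,
\begin{align*}
\E\cM_j\cM_l+o(1)&=\log\frac{(\omega-\omega')F(\omega)(1-F(\omega'))}{\omega\,(F(\omega)-F(\omega'))}\\
&=-\max(u(\omega),u(\omega'))-\log\frac{F(\omega)-F(\omega')}{\omega-\omega'}\\
&\qquad+\log(1-F(\omega))+\log(1-F(\omega')).
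\end{align*}
Multiply by the jump sizes of $\phi$ and $\psi$, and sum. The last two terms disappear, because the jumps of each function add up to $0$. The first two give exactly $\cQ_N(\phi_N,\psi_N)$, where $\phi_N,\psi_N$ have their jumps at the points $u(\omega),u(\omega')$. Since $\phi_N\to\phi$ and $\psi_N\to\psi$ in $L^2$, the claim follows from \eqref{LM}.

We can now conclude. Let $f\in\cD$. Apply Proposition \ref{angular} to $f-f_0$ in regime (G), with $\Phi=e^{\ii\xi X_N(f_0)}$. Together with \eqref{radclt}, it shows that the two parts of $X_N(f)$ are asymptotically Gaussian and independent. They are also uncorrelated. Since $\bx_N$ and $\bx_1$ tend to the endpoints of $I$, their variances add up to $v_N+\cQ_N(f_0',f_0')+o(1)=\Sigma_{\nu_N}(f)+o(1)$. This proves \eqref{clt}. \qed

\subsection{The converse}
Suppose that Assumption \ref{gap} fails. Along a subsequence, $y_{j+1}\to\alpha$ and $y_j\to\beta$ for some $j=j_N$, with $0\le\alpha<\beta\le\infty$. Note that $\kappa_l(s)\ge(s-\bx_l)\p(x_l>s)$ and $\kappa_l(s)\ge(\bx_l-s)\p(x_l\le s)$. By Lemma \ref{moduli}(ii), if $[s,s']$ is at distance at least $\eps$ from all the $\bx_l$, then
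\begin{equation}\label{count}
\E\,\#\{l:s<\log|\lambda_l|^2\le s'\}\le\pi/\eps .
\end{equation}

If $(\alpha,\beta)=(0,\infty)$, then $\min_l|\bx_l|\to\infty$ by \eqref{local}. So $X_N(f)\to0$ in probability for all $f\in\cD$. But $\Sigma_{\nu_N}(f)\to\cE(f)$ when $f_0=0$, and \eqref{clt} fails.

Otherwise, choose $k\in\{j,j+1\}$ such that $y_k$ has a limit in $(0,\infty)$. By \eqref{local}, $\bx_k$ is bounded. We claim that $\sigma_k$ stays away from $0$. Suppose that $\sigma_k\to0$ along a subsequence. Then $e^{\mp x_k}/\E e^{\mp x_k}\to1$ in $L^1$, and under the law with this density $x_k$ and $x_{k\pm1}$ are exchangeable. So $x_{k\pm1}-\bx_k\to0$ in probability, hence in $L^2$ by (Q4). The same then holds for $x_{k\pm2}$, whenever these indices exist. By Lemma \ref{moduli}(i) and the identities $y_1=\E e^{x_1}$ and $1/y_N=\E e^{-x_N}$, we get $y_j/y_{j+1}\to1$, a contradiction.

Along a further subsequence, $x_k$ thus tends to a nondegenerate log-concave law. This law charges every interval close to its mean. By Lemma \ref{moduli}(iii), we may choose such an interval $(s,s')$ that stays away from all the $\bx_l$. By \eqref{count}, the eigenvalues in the corresponding open annulus converge in law, along a subsequence, to a finite point process $\Pi$. It is rotation invariant, and nonempty with positive probability.

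If \eqref{clt} held, then for every smooth $f\ge0$ with compact support in this annulus, $\int f\,\ud\Pi$ would be Gaussian and nonnegative, hence constant. So $\Pi$ would be deterministic. Being rotation invariant, it would be empty, a contradiction. \qed

\section{Proof of Theorem \ref{meso} and of the corollaries}\label{s:cor}

\begin{proof}[Proof of Theorem \ref{meso}]
By scaling and rotation, take $z_0=1$. The energy is conformally invariant, so by Theorem \ref{var} we may assume that $f\in C_c^\infty(\C)$. We may also perturb $\bT$ as in Section \ref{s:red}. Let $g(z)=f(d\log z)$, with $d=d_N$ and the principal logarithm. Then $\cE(g)=\cE(f)$ for large $N$, and $\cE\big(g-f(d(\cdot-1))\big)\to0$. Moreover $g_n(x)=d^{-1}\psi(dx,n/d)$, where
\[
\psi(s,\xi)=\frac1{2\pi}\int f(s/2+\ii\theta)e^{-\ii\xi\theta}\,\ud\theta
\]
is a Schwartz function with compact support in $s$. The energy of $g$ is a Riemann sum for $\iint(|\partial_s\psi|^2+\frac{\xi^2}4|\psi|^2)$. So the modes with $|n|\notin[d/K,Kd]$ carry an energy that is small for large $K$, uniformly for large $N$. By Theorem \ref{var}, we may discard them.

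The remaining function satisfies \eqref{class}, and Proposition \ref{angular} applies in regime (M). Since $\bx_N\le-\eps$ and $\bx_1\ge\eps$, the variance $v_N$ is the whole energy of that function. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conv}]
We have $y_1\to b_\nu^2$ and $y_N\to a_\nu^2$. By Lemmas \ref{A:sym} and \ref{A:Sigma}, every point in between is a limit of $y_j$'s. Hence Assumption \ref{gap} holds. By Lemma \ref{A:Sigma}, $\Sigma_{\nu_N}(f)\to\Sigma_\nu(f)$. Joint convergence follows from the linearity of $X_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{charpol}]
Apply Corollary \ref{conv} to $f=\varphi*\log|\cdot|$, which belongs to $\dot H^1$ because $\int\varphi=0$. This function is bounded, and harmonic outside $S_\nu$. So the sum in \eqref{Sigma} equals
\[
\cE(f)=-\frac12\iint\varphi(z)\varphi(w)\log|z-w|\,\ud^2z\,\ud^2w .
\]
Also $f_0'(x)=\frac12\int\varphi(z)\one_{x>\log|z|^2}\,\ud^2z$. Integrating $J_\nu$ in both variables gives the second term.
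\end{proof}

\section{Proof of Theorem \ref{weighted}}\label{s:w}

We may take $\bT$ diagonal and nonnegative. We treat the case $a>0$; when $a=0$, all negative powers are simply omitted. Below, $\bM$ is one of $\bI,\bM_1,\dots,\bM_k$.

\subsection{Powers of $\bA$}
For $n\ge1$, call \emph{direct} the variables $\Tr\bA^n\bM$ and $\ol{\Tr\bA^{-n}\bM}=\Tr(\bU\bT^{-1}\bV)^n\bM^*$. A product of direct variables has the form
\[
\sum_{i,j}\prod_{r=1}^p(\bU\bD_r\bV)_{i_rj_r}(\bC_r)_{j_ri_{\gamma(r)}},\qquad\bD_r=\bT^{\pm1}.
\]
The cycles of the permutation $\gamma$ correspond to the traces. On each cycle, exactly one $\bC_r$ is \emph{marked} and equals some $\bM$ or $\bM^*$. The others equal $\bI$.

Multiply this by the conjugate of a second such product, with data $\gamma',\bD_r',\bC_r'$. The mean is $0$ unless both products have the same length $p$. In that case, (Q6) gives
\[
\E\prod_r(\bU\bD_r\bV)_{i_rj_r}\ol{(\bU\bD'_r\bV)_{i'_rj'_r}}=\sum_{\sigma,\tau\in\mathfrak S_p}\one_{i=i'\circ\sigma}\one_{j=j'\circ\tau}\,w(\sigma,\tau),
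\]
where $w(\sigma,\tau)=\sum_{\sigma',\tau'}\Wg(\sigma'\sigma^{-1})\Wg(\tau'\tau^{-1})\,\Theta(\sigma',\tau')$. Here $\Theta(\sigma',\tau')$ is a product over the cycles of $\sigma'^{-1}\tau'$, and a cycle of length $c$ gives the trace of a product of $2c$ matrices $\bT^{\pm1}$. This trace is $O(N)$ if $c=1$. By the hypotheses on $\bT$, it is $o(N^c)$ if $c\ge2$. Hence
\[
N^pw(\sigma,\tau)=\one_{\sigma=\tau}\prod_r\frac1N\Tr\bD_r\bD'_{\sigma(r)}+o(1).
\]

The sum over the indices produces loops, one for each cycle of $\tau^{-1}\gamma'^{-1}\sigma\gamma$. A loop of length $c$ is a trace that alternates $c$ matrices $\bC_r$ and $c$ matrices $\bC_r'^*$. All of them have Hilbert--Schmidt norm $O(\sqrt N)$, so the trace is $O(N^c)$. It is $o(N^c)$ if $c\ge2$ and one of its matrices is unmarked. Thus only the terms with $\sigma=\tau$ survive, and in them every loop of length at least $2$ is entirely marked.

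In fact there is no such loop. Relabel the second product so that $\sigma=\mathrm{id}$, and suppose that $r'=\gamma'^{-1}\gamma(r)\ne r$. Then $\bC_r$, $\bC'_r$ and $\bC'_{r'}$ are marked. The other points of the $\gamma$-cycle of $r$ are unmarked, so $\gamma'=\gamma$ on them. Hence $r$ and $r'$ lie on the same cycle of $\gamma'$. This cycle would carry two marks, which is impossible.

So the surviving terms are those with $\sigma\gamma=\gamma'\sigma$. Such a $\sigma$ pairs each trace of the first product with a trace of the same length $n$ in the second, in one of $n$ cyclic positions. One position aligns the two marked matrices $\bC,\bC'$. The pair therefore has weight
\[
\Big(\frac1N\Tr\bD\bD'\Big)^n\Big(\frac1N\Tr\bC\bC'^*+(n-1)\,\frac{\Tr\bC}N\,\frac{\ol{\Tr\bC'}}N\Big).
\]
This is Wick's formula. Hence the variables $\Tr\bA^n\bM$, $n\ne0$, converge jointly to centered Gaussian variables $\cG_n(\bM)$, with the covariances of the theorem.

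\subsection{Tails of the series}
Consider the polynomials
\[
P(z)=\det(\bI-z\bA),\qquad P_\bM(z)=-\partial_\eps\det(\bI-z\bA e^{\eps\bM})\big|_{\eps=0}.
\]
Near $0$ we have $P_\bM(z)=P(z)\sum_{n\ge1}z^n\Tr\bA^n\bM$. The coefficient of $z^n$ in either polynomial is $\pm\Tr(\bB\,\Lambda^n\bA)$, where $\Lambda^n$ is the exterior power. For $P$, the matrix $\bB$ is the identity. For $P_\bM$, it is $\partial_\eps\Lambda^ne^{\eps\bM}|_{\eps=0}$, and the Cauchy--Schwarz inequality gives $\|\bB\|_{\rm HS}^2\le\binom Nnn^2\|\bM\|_{\rm HS}^2/N$. By Schur orthogonality,
\[
\E|\Tr(\bB\,\Lambda^n\bA)|^2=\hat e_n\tbinom Nn^{-1}\|\bB\|_{\rm HS}^2\le Cn^2y_1^n .
\]

So $P$ and $P_\bM$ are tight as holomorphic functions on $\{|z|<1/b\}$. Their Taylor coefficients converge jointly in law, by the previous subsection. The limit of $P$ is $\exp(-\sum_{n\ge1}z^n\cG_n(\bI)/n)$, which has no zero. Thus, for every $\eps>0$ and with probability tending to one, $\bA$ has no eigenvalue of modulus at least $b+\eps$. Moreover, $P_\bM/P$ converges in law to $\sum_{n\ge1}z^n\cG_n(\bM)$, uniformly on $\{|z|\le1/(b+\eps)\}$.

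The same holds jointly for $\bA^{-1}$, with $1/a$ in place of $b$. Cauchy's formula on the circles of radii $b+\eps$ and $a-\eps$ now gives the stated convergence.

\subsection{Independence}
Let the $\bM_i$ be traceless, and let $Y$ be the vector of the theorem, set to $0$ when undefined. Define $Y'$ in the same way with the matrices $\bW\bM_i\bW^*$, where $\bW$ is an independent Haar unitary matrix. Given the unitary conjugacy class of $\bA$, the vectors $Y$ and $Y'$ are independent and have the same law. Let $\varphi$ be their conditional characteristic function at a fixed point.

By (Q6), $N^{-1}\Tr\bM_i\bW\bM_j\bW^*\to0$ in $L^2$, and likewise with $\bM_j^*$. The convergence just proved, applied conditionally on $\bW$, shows that $Y$ and $Y'$ are asymptotically independent. So $\E|\varphi|^2-|\E\varphi|^2\to0$. Hence the conditional law of $Y$ given the spectrum converges in probability to the Gaussian limit. \qed

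\appendix
\section{}

\subsection{Quoted results}\label{A:quoted}
\begin{itemize}
\item[(Q1)] In the complex Schur decomposition, Lebesgue measure has Jacobian proportional to $|\Delta(z)|^2$, where $z$ is the diagonal and all orderings are counted. In the QR decomposition with positive diagonal $(r_j)$, the Jacobian is proportional to $\prod_jr_j^{2(N-j)+1}$. See \cite[Section 2]{KK}.
\item[(Q2)] Let $t_1>\dots>t_N>0$ and $\mathcal B(\alpha)=\det(t_i^{\alpha_j})/\prod_{j<l}(\alpha_j-\alpha_l)$. The Gelfand--Naimark formula states that $\E e^{\langle\xi,x\rangle}=\mathcal B(\alpha^0+\xi)/\mathcal B(\alpha^0)$; see \cite{KK,GS}.

Consider the polytope of interlacing triangular arrays with $N$th row $(\log t_i)$. For such an array, let $x_j$ be the sum of row $j$ minus the sum of row $j-1$. Integrating one row at a time gives $\int e^{\langle\alpha,x\rangle}=\mathcal B(\alpha)$; see \cite{Bar}. We write $\p_\alpha$ for the law of $x$ under the density $e^{\langle\alpha,x\rangle}/\mathcal B(\alpha)$.
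\item[(Q3)] If a probability density on $\R^n$ satisfies $q(v\vee v')q(v\wedge v')\ge q(v)q(v')$, then bounded nondecreasing functions have nonnegative covariance. This is the FKG inequality; see \cite{KR}.
\item[(Q4)] Linear images and weak limits of log-concave laws are log-concave. A real log-concave variable $\xi$ with variance $\sigma^2$ satisfies $\p(|\xi-\E\xi|>r\sigma)\le e^{1-r}$. See \cite[Section 5]{LV}.
\item[(Q5)] Consider an array of centered martingales. If the sum of the third absolute moments of the increments tends to $0$, and the bracket tends in probability to a constant $v$, then the terminal value tends in law to $\cN(0,v)$. See \cite[Chapter 3]{HH}.
\item[(Q6)] For a Haar unitary matrix and $N\ge p$,
\[
\E\prod_{r\le p}\bU_{i_rj_r}\ol{\bU_{i'_rj'_r}}=\sum_{\sigma,\tau\in\mathfrak S_p}\one_{i=i'\circ\sigma}\one_{j=j'\circ\tau}\Wg(\tau\sigma^{-1}),
\]
and $N^p\Wg(\sigma)=\one_{\sigma=\mathrm{id}}+O(1/N)$. See \cite{CS}.
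\end{itemize}

\subsection{Two elementary lemmas}
Inequality \eqref{darroch} below is a form of Darroch's rule \cite{Dar}, and the convergence of the $y_j$ is also proved in \cite{AFPU}.

\begin{lem}\label{A:sym}
Let $\mu_1,\dots,\mu_n>0$. Put $\omega_j=e_j(\mu)/e_{j-1}(\mu)$ and $p_i^j=e_j((\mu_k)_{k\ne i})/e_j(\mu)$. Then
\begin{equation}\label{rec}
\sum_ip_i^j=n-j,\qquad0\le p_i^j\le p_i^{j-1}\le1,\qquad\omega_j(1-p_i^j)=\mu_ip_i^{j-1}.
\end{equation}
For $\mu=(t_1,\dots,t_N)$,
\begin{equation}\label{darroch}
N-j\le NF_{\nu_N}(\omega_j)\le N-j+1 .
\end{equation}
If $\nu_N\to\nu\ne\delta_0$ weakly and $j/N=1-F_\nu(\omega)+o(1)$, then $\log y_j\to u_\nu(\omega)$ and $\log(y_j/y_{j+1})=O(1/N)$, locally uniformly in $\omega>0$.
\end{lem}

\begin{proof}
The first identity is a count. The last one is the expansion of $e_j$ with respect to $\mu_i$. That expansion and Newton's inequalities show that $1/p_i^j$ increases with $j$. From \eqref{rec} we get $p_i^j\le\omega_j/(\omega_j+\mu_i)\le p_i^{j-1}$, and summing gives \eqref{darroch}.

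If $\nu_N\to\nu$, then $F_{\nu_N}\to F_\nu$ locally uniformly with derivatives, and $F_\nu'>0$. So \eqref{darroch} gives $\omega_j\to\omega$ and $\omega_j-\omega_{j+1}=O(1/N)$. Finally, $y_j=j\omega_j/(N-j+1)$.
\end{proof}

\begin{lem}\label{A:Sigma}
Let $I_\nu=(\log a_\nu^2,\log b_\nu^2)$. Unless $\nu$ is a Dirac mass, $u_\nu$ is an increasing diffeomorphism from $(0,\infty)$ onto $I_\nu$. For all real $\phi,\psi$,
\[
\Big|\iint(\phi\circ u_\nu)(\omega)\,(\psi\circ u_\nu)(\omega')\,J_\nu(\omega,\omega')\,\ud\omega\,\ud\omega'\Big|\le\|\phi\|_{L^2(I_\nu)}\|\psi\|_{L^2(I_\nu)},
\]
and $0\le\Sigma_\nu\le2\cE$. If $\nu_k\to\nu$ weakly, $a_{\nu_k}\to a_\nu$ and $b_{\nu_k}\to b_\nu$, then $\Sigma_{\nu_k}(f)\to\Sigma_\nu(f)$ for all $f\in\dot H^1$.
\end{lem}

\begin{proof}
Drop the index $\nu$. The divided difference of $F$ is the total mass of the measure $t\,\ud\nu(t)/((\omega+t)(\omega'+t))$. So $J$ is the covariance of $(\omega+t)^{-1}$ and $(\omega'+t)^{-1}$ under the normalized version of this measure, and $J\ge0$. Integration gives
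\[
\int_0^\infty J(\omega,\omega')\,\ud\omega'=\frac1\omega-\frac{F'(\omega)}{1-F(\omega)}-\frac{F'(\omega)}{F(\omega)-\nu(\{0\})}\le u'(\omega).
\]
If $\nu$ is not a Dirac mass, then either $J>0$ or $\nu(\{0\})>0$, and in both cases $u'>0$. The limits of $u$ at $0$ and $\infty$ follow by monotone convergence. The Cauchy--Schwarz inequality for the measure $J\,\ud\omega\,\ud\omega'$ gives the bilinear bound. Since $\cE_n(f;x_-,x_+)\le\cE_n(f;-\infty,\infty)$, the bounds on $\Sigma_\nu$ follow.

By these bounds, it suffices to prove continuity on dense sets. For $f\in\cD$, the sum in \eqref{Sigma} is continuous in the two radii. In the double integral, we may replace $f_0'$ by a continuous compactly supported function that vanishes near the endpoints of $I_\nu$. The integrals then run over a fixed compact set, on which $u_{\nu_k}$ and $J_{\nu_k}$ converge uniformly.
\end{proof}

\end{document}
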